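\documentclass[11pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restateA}{Theorem~\ref{thm:proportional}}
\newtheorem*{restateB}{Corollary~\ref{cor:kaehler}}
\newtheorem*{restateC}{Theorem~\ref{thm:failure}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
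\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{The signature under measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaboriau proved that closed aspherical manifolds with measure equivalent fundamental groups have proportional Euler characteristics. We decide the corresponding question for the signature. It is proportional, up to sign, as soon as one of the two cocycles of the coupling is sufficiently integrable, and in negative curvature $L^1$ suffices. Without integrability, proportionality fails in every dimension $4k$, and not even the vanishing of the signature is preserved.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be closed oriented aspherical manifolds with fundamental groups $\Gamma$ and $\Lambda$. (Manifolds are smooth and connected throughout.) If both are quotients of the same symmetric space, then their characteristic numbers are proportional by Hirzebruch's principle \cite{hirzebruch}. The isometry group of the symmetric space is an example of a measure equivalence coupling, that is, a measure space $(\Omega,\mu)$ with commuting actions of $\Lambda$ and $\Gamma$ that have fundamental domains $X$ and $Y$ of finite measure. Gaboriau \cite{gaboriau-betti} showed that for the Euler characteristic nothing more than such a coupling is needed: the $\ell^2$--Betti numbers are proportional, and hence
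\begin{equation}\label{eqn:gaboriau}
\mu(X)\cdot\chi(M)=\mu(Y)\cdot\chi(N).
\end{equation}

Further proportionality principles have been obtained by restricting the cocycles of the coupling. Bader, Furman and Sauer \cite{bfs-subdivision,bfs-rigidity} treated the simplicial volume for integrable couplings of hyperbolic groups, and L\"oh and Pagliantini \cite{loeh-pagliantini} treated the integral foliated simplicial volume for bounded couplings. For the signature, which in dimension four is the only other rational characteristic number, we know of no result in either direction. The nearest one is the invariance of foliated signatures under leafwise homotopy equivalences of compact foliated manifolds, see Benameur and Heitsch \cite{benameur-heitsch}. It corresponds to the situation where both cocycles are bounded.

In this article we determine whether \eqref{eqn:gaboriau} has an analogue for the signature. The groups do not see the orientations, so only absolute values can be compared. The answer depends on integrability, in the sense of Definition~\ref{def:coupling}:

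\begin{restateA}
For every closed oriented aspherical manifold $N$ of dimension $n=4k$ there is a function $\psi_N$ with the following property. Let $M$ be a closed oriented aspherical $n$--manifold and $\Omega$ a coupling of $\pi_1(M)$ and $\pi_1(N)$ whose $\pi_1(N)$--valued cocycle is $\psi_N$--integrable. Then
\[\mu(X)\cdot|\sign(M)|=\mu(Y)\cdot|\sign(N)|.\]
The hypothesis holds if this cocycle is bounded, if it is $L^n$ and $N$ is non-positively curved, or if it is $L^1$ and $N$ is negatively curved.
\end{restateA}

No condition is imposed on the second cocycle. The ratio $|\sign|/\chi$ thus becomes an invariant of suitably integrable measure equivalence, and it separates groups that the $\ell^2$--Betti numbers do not. For instance, the $\ell^2$--Betti numbers of a negatively curved K\"ahler surface are concentrated in degree two \cite{gromov}, but we obtain:

\begin{restateB}
There are infinitely many negatively curved projective surfaces whose fundamental groups are pairwise not $L^1$--measure equivalent.
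\end{restateB}

For unrestricted couplings the principle is false:

\begin{restateC}
For every $k\geq1$ there are $c>0$ and a single measure equivalence class of groups such that every rational number in $[-c,c]$ equals $\sign(M)/\chi(M)$ for a closed oriented aspherical $4k$--manifold $M$ with $\pi_1(M)$ in that class. For $k=1$ these manifolds can be taken to be surface bundles over surfaces.
\end{restateC}

To prove Theorem~\ref{thm:proportional} we use the coupling in place of a map $M\to N$. The chain map it induces is the homological version of the induction of Monod and Shalom \cite{monod-shalom}. As in Sauer's approach \cite{sauer} to Gaboriau's theorem, this chain map is always an equivalence over a ring of affiliated operators. The new point is that integrability gives it a degree, and that it multiplies the $\ell^2$--intersection form by this degree. The degree cannot vanish when the form is non-zero, which is why one cocycle suffices. Theorem~\ref{thm:failure} rests on Gaboriau's discovery \cite{gaboriau-free} that the boundary of a handle is a measure free factor.

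\section{Preliminaries on \texorpdfstring{$\ell^2$}{l2}--signatures}

Let $\A$ be a von Neumann algebra with a faithful normal finite trace $\tau$, and let $\U$ be the $*$--algebra of affiliated operators. It is complete with respect to convergence in measure, and the algebraic operations are continuous \cite{nelson}. The left and right support projections of an element $T\in\U$ have equal trace, and the left support lies in $T\U$; see \cite[Chapter~8]{lueck}. For self-adjoint $A\in\U$ let $n_\pm(A)$ be the trace of the spectral projection of $\pm A$ for $(0,\infty)$, and put $\sign_\tau A=n_+(A)-n_-(A)$. Sylvester's law takes the following form.

\begin{lemma}\label{lem:sylvester}
For $A,L\in\U$ with $A$ self-adjoint we have $n_\pm(L^*AL)\leq n_\pm(A)$.
\end{lemma}
\begin{proof}
Let $p$ be the positive spectral projection of $L^*AL$, and $A_+$ the positive part of $A$. Then $0\leq pL^*ALp\leq pL^*A_+Lp$, and the middle term has support $p$. So the last term has support $p$ as well, while the trace of its support is at most $n_+(A)$. For $n_-$ replace $A$ by $-A$.
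\end{proof}

Now let $M$ be a closed oriented manifold of dimension $n=2m$, with $m$ even and $\Gamma=\pi_1(M)$. We triangulate $M$, order the vertices, and lift the ordered simplices to the universal covering. They form a basis $S_M$ of the integral chain complex $C_*(\tM)$, which $\Gamma$ permutes freely. We write $[\tM]$ for the locally finite fundamental cycle, and
\[\Delta[v_0,\dots,v_j]=\sum_{i=0}^j[v_0,\dots,v_i]\otimes[v_i,\dots,v_j]\]
for the Alexander--Whitney diagonal, on simplicial as well as on singular chains. A formal sum $\sum T(s,s')\,s\otimes s'$ is identified with the matrix $T$. Applying $f\otimes f'$ then turns $T$ into $fTf'^{\T}$, where $\T$ denotes the transpose.

Let $\Phi_M$ be the component of $\Delta[\tM]$ in bidegree $(m,m)$. It is a bounded operator on the $\ell^2$--chains of degree $m$, and it represents the cup product pairing. On this Hilbert space we have the Hodge decomposition $1=b_M+e_M+c_M$, where $b_M$ and $c_M$ project onto the closures of the images of $\partial$ and $\partial^*$. Thus $b_M+e_M$ projects onto the cycles and $e_M+c_M$ onto the cocycles. The \emph{$\ell^2$--intersection form} is $Q_M=e_M\Phi_Me_M$. A coboundary pairs trivially with every cocycle, so
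\begin{equation}\label{eqn:cocycles}
(e_M+c_M)\,\Phi_M\,(e_M+c_M)=Q_M.
\end{equation}
The operator $Q_M$ is self-adjoint by graded commutativity, and it has support $e_M$ by Poincar\'e duality. With the von Neumann trace of $\Gamma$ we have
\begin{equation}\label{eqn:atiyah}
\tr_\Gamma e_M=b_m^{(2)}(M),\qquad\sign_{\tr_\Gamma}Q_M=\sign(M).
\end{equation}
The second equation is Atiyah's $L^2$--index theorem \cite{atiyah} for the signature operator, in the simplicial form established by L\"uck and Schick \cite{lueck-schick}.

\section{The chain map induced by a coupling}

In this section $M$ and $N$ are closed oriented aspherical manifolds of dimension $n=4k=2m$, with fundamental groups $\Gamma$ and $\Lambda$. We fix a word length $|\cdot|$ on $\Lambda$. Null sets are discarded without mention.

\begin{definition}\label{def:coupling}
A \emph{coupling} of $\Gamma$ and $\Lambda$ is a non-zero standard $\sigma$--finite measure space $(\Omega,\mu)$ with a measure-preserving action of $G=\Gamma\times\Lambda$ such that
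\[\Omega=\bigsqcup_{\lambda\in\Lambda}\lambda X=\bigsqcup_{\gamma\in\Gamma}\gamma Y\]
for sets $X,Y$ of finite measure. Groups that admit a coupling are \emph{measure equivalent}.

Define $r\colon\Omega\to\Lambda$ by $\omega\in r(\omega)X$. Let $\psi\colon[0,\infty)\to[0,\infty)$ be non-decreasing. The $\Lambda$--valued cocycle of the coupling is \emph{$\psi$--integrable} if $X$ can be chosen so that
\[\int_X\psi\big(|r(\gamma x)|\big)\,d\mu(x)<\infty\qquad\text{for all }\gamma\in\Gamma.\]
For $\psi(t)=t^p$ we say that the cocycle is $L^p$. It is \emph{bounded} if each function $x\mapsto|r(\gamma x)|$ is essentially bounded on $X$. An \emph{$L^p$--measure equivalence} is a coupling for which the cocycles with values in $\Lambda$ and in $\Gamma$ are both $L^p$.
\end{definition}

Measure equivalence is an equivalence relation. It holds between commensurable groups, and between groups that act freely and with the same orbits on a probability space, preserving the measure \cite{furman}.

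Fix a coupling and put $S=S_M\sqcup S_N$. The group $G$ acts on $S$ through its two factors, and it acts freely on $\Omega\times S$. If $S_M^0$ and $S_N^0$ are sets of orbit representatives, then
\[D=(X\times S_M^0)\sqcup(Y\times S_N^0)\]
is a fundamental domain of finite measure. The sets $\{(\omega,s,s')\mid(\omega,s)\in D\}$ and $\{(\omega,s',s)\mid(\omega,s)\in D\}$ are two fundamental domains in $\Omega\times S\times S$. This gives the mass transport principle
\begin{equation}\label{eqn:transport}
\int_D\sum_{s'\in S}\varphi(\omega,s,s')=\int_D\sum_{s'\in S}\varphi(\omega,s',s)
\end{equation}
for measurable $G$--invariant functions $\varphi\geq0$.

By a \emph{matrix} we mean a measurable $G$--invariant function $(\omega,s',s)\mapsto T_\omega(s',s)$. The matrices for which $T_\omega$ is a bounded operator on $\ell^2(S)$, with essentially bounded norm, form a von Neumann algebra $\A$. By \eqref{eqn:transport},
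\[\tau(T)=\int_DT_\omega(s,s)\]
is a faithful normal finite trace on it. Operators such as $\partial$, $e_M$, $Q_M$ and $Q_N$ belong to $\A$ as matrices that do not depend on $\omega$. From \eqref{eqn:atiyah} we get
\begin{equation}\label{eqn:traces}
\begin{aligned}
\tau(e_M)&=\mu(X)\,b_m^{(2)}(M),&\qquad\sign_\tau Q_M&=\mu(X)\sign(M),\\
\tau(e_N)&=\mu(Y)\,b_m^{(2)}(N),&\sign_\tau Q_N&=\mu(Y)\sign(N).
\end{aligned}
\end{equation}

A real matrix is \emph{column-finite} if almost surely each of its columns has finite support, and \emph{row-finite} if its transpose is column-finite. The next lemma is of a known type, compare \cite{sauer}.

\begin{lemma}\label{lem:matrices}
There is a ring homomorphism $T\mapsto\widehat T$ from the column-finite matrices to $\U$ that is the identity on those lying in $\A$. If $T$ is also row-finite, then $\widehat{T^\T}=\widehat T^{\,*}$.
\end{lemma}
\begin{proof}
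The two projections $(\Omega\times S\times S)/G\to(\Omega\times S)/G$ are countable-to-one. By the Lusin--Novikov theorem their domain is a union of Borel sets $\Theta_1,\Theta_2,\dots$ on each of which both are injective. Let $p_j\in\A$ be the diagonal projection that selects those columns of $T$ whose non-zero entries lie in $\Theta_1\cup\dots\cup\Theta_j$ and have modulus at most $j$. Then $p_j$ increases to $1$. The matrix $Tp_j$ has at most $j$ non-zero entries in each row and column, so $Tp_j\in\A$. The sequence $Tp_j$ is Cauchy in measure, and we let $\widehat T$ be its limit. It satisfies $\widehat Tp=Tp$ for every diagonal projection $p$ with $Tp\in\A$, and this property determines it. Additivity follows.

Let $T'$ be a second column-finite matrix. There are diagonal projections $q_j$ increasing to $1$ such that $T'q_j\in\A$ and $T'q_j=p_jT'q_j$. Then
\[\widehat T\,\widehat{T'}q_j=(Tp_j)(T'q_j)=TT'q_j,\]
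which proves multiplicativity. Finally, if $Tp$ and $T^\T p$ lie in $\A$ for a diagonal projection $p$, then $(p\widehat Tp)^*=pT^\T p=p\,\widehat{T^\T}p$. Letting $p$ increase to $1$ gives the last claim.
\end{proof}

From now on we omit the hat. Next we fix the data on $N$ that determine the function $\psi_N$. For a singular simplex $\sigma$ in $\tN$ let $K(\sigma)$ be the smallest subcomplex that contains its image. Since $\tN$ is contractible, we can assign to every tuple $\bar\lambda\in\Lambda^{j+1}$ a singular $j$--simplex $\str(\bar\lambda)$, equivariantly and compatibly with faces. We define $\psi_N(t)$ as the largest number of simplices in $K(\str(\bar\lambda))$, where $\bar\lambda$ runs over the $(n+1)$--tuples of diameter at most $t$. Up to translation there are only finitely many of these.

\begin{lemma}\label{lem:filling}
\leavevmode
\begin{enumerate}
\item\label{itm:growth}
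If $N$ is non-positively curved, one can arrange $\psi_N(t)\leq C(1+t)^n$. If $N$ is negatively curved, one can arrange $\psi_N(t)\leq C(1+t)$.
\item\label{itm:retraction}
There are an equivariant augmentation-preserving chain map $\theta$ from the singular complex $\Sing_*(\tN)$ to $C_*(\tN)$ and an equivariant map $\eta$ of degree one from $\Sing_*(\tN)$ to $C_*(\tN)\otimes C_*(\tN)$ with
\[(\theta\otimes\theta)\Delta-\Delta\theta=\partial\eta+\eta\partial,\]
such that $\theta(\sigma)$ and $\eta(\sigma)$ involve only simplices of $K(\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~\ref{itm:growth} let $\str(\bar\lambda)$ be the iterated geodesic cone on the orbit points $\lambda_0o,\dots,\lambda_jo$. Its diameter is $O(t)$. If two geodesics have a common endpoint and their other endpoints are at distance at most $R$, then they stay within distance $R$ of each other. Hence, by induction on $j$, the simplex is covered by $O((1+t)^j)$ balls of bounded radius. In negative curvature triangles are thin, and the same induction shows that the simplex lies in a bounded neighborhood of its edges. It is then covered by $O(1+t)$ such balls. By cocompactness each ball meets boundedly many simplices.

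For part~\ref{itm:retraction} let $i\colon C_*(\tN)\to\Sing_*(\tN)$ be the inclusion. We construct $\theta$ together with a homotopy $P$ such that $1-i\theta=\partial P+P\partial$ and $P(\sigma)$ lies in $K(\sigma)$. We proceed by induction on the dimension, over orbit representatives $\sigma$. The chain $\sigma-P\partial\sigma$ lies in $K=K(\sigma)$ and has boundary $i\theta\partial\sigma$. As $\Sing_*(K)/iC_*(K)$ is acyclic, this chain has the form $i(z)+\partial y$ with $z$ and $y$ in $K$. Set $\theta(\sigma)=z$ and $P(\sigma)=y$. For $\sigma=i(s)$ we take $z=s$ and $y=0$, so that $\theta i=1$. Since $i$ commutes with $\Delta$,
\[(\theta\otimes\theta)\Delta-\Delta\theta=(\theta\otimes\theta)\Delta(1-i\theta),\]
and $\eta=(\theta\otimes\theta)\Delta P$ is as required.
\end{proof}

Every $\omega\in\Omega$ defines a map $u_\omega\colon\Gamma\to\Lambda$ by $u_\omega(\gamma)=r(\gamma^{-1}\omega)$. These maps satisfy $u_{(\gamma_0,\lambda_0)\omega}(\gamma_0\gamma)=\lambda_0u_\omega(\gamma)$. Choose an equivariant map $\kappa$ from the vertices of $\tM$ to $\Gamma$ and put
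\[F_\omega[v_0,\dots,v_j]=\str\big(u_\omega(\kappa v_0),\dots,u_\omega(\kappa v_j)\big),\qquad f_\omega=\theta\circ F_\omega\colon C_*(\tM)\to C_*(\tN).\]
The map $F_\omega$ is compatible with faces, so it commutes with $\partial$ and with $\Delta$. The family $f$ is a column-finite matrix, and we call it the \emph{chain map induced by the coupling}.

\begin{lemma}\label{lem:chain-map}
The induced chain map has the following properties:
\begin{enumerate}
\item\label{itm:equivalence}
It has a chain homotopy inverse $g$ such that $g$ and both homotopies are column-finite matrices.
\item\label{itm:degree}
If the $\Lambda$--valued cocycle is $\psi_N$--integrable, then $f$ is row-finite, and there are a $G$--invariant function $d\colon\Omega\to\Z$ and column-finite matrices $T_1,T_2$ with
\[f\,\Phi_M\,f^\T-d\cdot\Phi_N=\partial\,T_1+T_2\,\partial^\T.\]
\end{enumerate}
\end{lemma}
\begin{proof}
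For property~\ref{itm:equivalence}, define $g$ in the same way with the roles of $M$ and $N$ exchanged. Then $g_\omega f_\omega$ is an augmentation-preserving self-map of the acyclic complex $C_*(\tM)$. We build a homotopy $H$ to the identity by induction on the degree. For $(\omega,s)\in X\times S_M^0$ let $H_\omega(s)$ be the first chain, in a fixed enumeration, whose boundary is the cycle $g_\omega f_\omega(s)-s-H_\omega(\partial s)$, and extend equivariantly. This is measurable and column-finite. The composition $fg$ is treated likewise.

For property~\ref{itm:degree}, write $K_\omega(s)=K(F_\omega s)$. The function $\ell_\gamma(\omega)=|r(\omega)^{-1}r(\gamma\omega)|$ is $\Lambda$--invariant and equals $|r(\gamma\omega)|$ on $X$. So $\psi_N\circ\ell_\gamma$ is integrable over every $\Lambda$--fundamental domain. The distance between $u_\omega(\gamma)$ and $u_\omega(\gamma')$ is $\ell_{\gamma'^{-1}\gamma}(\gamma^{-1}\omega)$. For an $n$--simplex $s=[v_0,\dots,v_n]$ it follows that
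\[\int_X\#K_\omega(s)\,d\mu\leq\sum_{i,j}\int_X\psi_N\big(|u_\omega(\kappa v_i)^{-1}u_\omega(\kappa v_j)|\big)\,d\mu<\infty.\]
Now apply \eqref{eqn:transport} to the indicator function of the condition that $s$ is an $n$--simplex of $\tM$ and $s'\in K_\omega(s)$. We find that, almost surely, each simplex of $\tN$ lies in $K_\omega(s)$ for only finitely many $n$--simplices $s$. The same then holds for $s$ of any dimension, because $K_\omega$ is monotone with respect to faces.

Consequently $f$ is row-finite, and both $f_\omega$ and $h_\omega=\eta\circ F_\omega$ can be applied to locally finite chains. The cycle $f_\omega[\tM]$ is locally finite and of top degree on the connected oriented manifold $\tN$. It therefore equals $d(\omega)[\tN]$ for an integer $d(\omega)$, which is $G$--invariant. The formal sum $h_\omega[\tM]$ is a column-finite matrix, since a given simplex of $\tN$ occurs in only finitely many of the finite chains $h_\omega(s)$. By Lemma~\ref{lem:filling} we have $(f\otimes f)\Delta-\Delta f=\partial h+h\partial$. Evaluating on the cycle $[\tM]$ gives
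\[(f\otimes f)\Delta[\tM]-d\cdot\Delta[\tN]=\partial\big(h[\tM]\big).\]
The component of bidegree $(m,m)$ is the asserted identity, with $T_1$ and $T_2$ the components of $h[\tM]$ in bidegrees $(m+1,m)$ and $(m,m+1)$.
\end{proof}

\section{Proof of the main results}

We begin with the proportionality principle and its application. After that we turn to the counterexamples.

\begin{theorem}\label{thm:proportional}
For every closed oriented aspherical manifold $N$ of dimension $n=4k$ there is a function $\psi_N$ with the following property. Let $M$ be a closed oriented aspherical $n$--manifold and $\Omega$ a coupling of $\pi_1(M)$ and $\pi_1(N)$ whose $\pi_1(N)$--valued cocycle is $\psi_N$--integrable. Then
\[\mu(X)\cdot|\sign(M)|=\mu(Y)\cdot|\sign(N)|.\]
The hypothesis holds if this cocycle is bounded, if it is $L^n$ and $N$ is non-positively curved, or if it is $L^1$ and $N$ is negatively curved.
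\end{theorem}
\begin{proof}
Let $\psi_N$ be the function from the previous section. A bounded cocycle is $\psi$--integrable for every $\psi$, and the other two cases of the last sentence follow from Lemma~\ref{lem:filling}. By Lemma~\ref{lem:matrices} the identities of Lemma~\ref{lem:chain-map} hold in $\U$, with $f^\T=f^*$.

\textbf{1)}
We show that $f$ identifies the harmonic chains. Since $e_N\partial=0=\partial e_N$ and $fg$ is homotopic to the identity, we have $e_Nfge_N=e_N$. From $\partial ge_N=g\partial e_N=0$ we get $ge_N=(b_M+e_M)ge_N$. From $e_Nf\partial=e_N\partial f=0$ and $b_M\in\partial\,\U$ we get $e_Nfb_M=0$. Hence
\[(e_Nfe_M)(e_Mge_N)=e_N,\qquad\text{and symmetrically}\qquad(e_Mge_N)(e_Nfe_M)=e_M.\]
So $L=e_Mf^*e_N$ and $L'=e_Ng^*e_M$ satisfy $LL'=e_M$ and $L'L=e_N$. In particular $\tau(e_M)=\tau(e_N)$, which by \eqref{eqn:traces} reads
\begin{equation}\label{eqn:betti}
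\mu(X)\,b_m^{(2)}(M)=\mu(Y)\,b_m^{(2)}(N).
\end{equation}
If these numbers vanish, then $Q_M=0=Q_N$ and both signatures are zero. We may thus assume that they are positive.

\textbf{2)}
We compare the intersection forms. Since $\partial^*f^*e_N=f^*\partial^*e_N=0$, we have $f^*e_N=(e_M+c_M)f^*e_N$. By \eqref{eqn:cocycles} this implies $e_Nf\Phi_Mf^*e_N=L^*Q_ML$. Now multiply the identity of Lemma~\ref{lem:chain-map}, property~\ref{itm:degree}, by $e_N$ on both sides. Its right-hand side is annihilated, and we obtain
\begin{equation}\label{eqn:forms}
L^*Q_ML=d\cdot Q_N.
\end{equation}

\textbf{3)}
Choose an integer $d_0$ such that $\Omega'=\{d=d_0\}$ has positive measure. This set is $G$--invariant, so it is a coupling with fundamental domains $X'=X\cap\Omega'$ and $Y'=Y\cap\Omega'$. All of the above restricts to it, and we now compute in the algebra of $\Omega'$.

By \eqref{eqn:forms} we have $L^*Q_ML=d_0Q_N$, and hence $Q_M=L'^*(d_0Q_N)L'$. The operator $Q_M$ has support $e_M\neq0$, so $d_0\neq0$. Lemma~\ref{lem:sylvester}, applied to both equations, gives $n_\pm(Q_M)=n_\pm(d_0Q_N)$. By \eqref{eqn:traces} this yields
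\[\mu(X')\cdot|\sign(M)|=\mu(Y')\cdot|\sign(N)|.\]
Finally, \eqref{eqn:betti} holds for $\Omega'$ as well as for $\Omega$. Therefore $\mu(X')/\mu(Y')=\mu(X)/\mu(Y)$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:kaehler}
There are infinitely many negatively curved projective surfaces whose fundamental groups are pairwise not $L^1$--measure equivalent.
\end{corollary}
\begin{proof}
Stover and Toledo \cite{stover-toledo} provide a smooth compact quotient $V$ of the complex $2$--ball and a smooth totally geodesic divisor $C\neq\emptyset$ in $V$ with the following property. For every $l\geq2$, some finite unramified cover of $V$ has a cyclic $l$--fold cover $W_l$ that is branched along the preimage of $C$. By a theorem of Zheng \cite[Theorem~1]{zheng} the projective surface $W_l$ has a K\"ahler metric of negative sectional curvature. Put $W_1=V$.

We have $K_V^2=3\chi(V)$, $C^2=\chi(C)/2$ and $K_V\cdot C=-3\chi(C)/2$. Let $u=1-1/l$, and let $\nu$ be the degree of $W_l\to V$. The canonical class of $W_l$ is the pullback of $K_V+uC$, so
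\[c_1^2(W_l)=\nu\Big(3\chi(V)-3u\chi(C)+\tfrac12u^2\chi(C)\Big),\qquad\chi(W_l)=\nu\big(\chi(V)-u\chi(C)\big).\]
Using $3\sign=c_1^2-2\chi$ and writing $t=-\chi(C)/\chi(V)>0$, we find
\[\frac{3\sign(W_l)}{\chi(W_l)}=1-\frac{tu^2}{2(1+tu)}.\]
This number is positive and strictly decreasing in $l$. By Theorem~\ref{thm:proportional} and \eqref{eqn:gaboriau}, no two of the groups $\pi_1(W_l)$ are $L^1$--measure equivalent.
\end{proof}

The counterexamples come from the next lemma, which is not new. The underlying free splitting is due to Gaboriau \cite{gaboriau-free}, and for arbitrary actions to Conley, Gaboriau, Marks and Tucker-Drob \cite{cgmt}. The sliding of edges in the last step is as in Hjorth \cite{hjorth}. We derive the form that we need from the following theorem of \cite{cgmt}: a locally finite measure-preserving Borel graph on a standard probability space, whose components are infinite and not two-ended, has a measurable spanning subforest in which almost every component is one-ended.

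\begin{lemma}\label{lem:handle}
Let the free group $\langle a,b\rangle$ act freely on a standard probability space $Z$, preserving the measure, and assume that $w=[a,b]$ acts ergodically. Then there is a measure-preserving transformation $t$ such that $w$ and $t$ generate a free action of a free group of rank two with the same orbits.
\end{lemma}
\begin{proof}
Each orbit is the vertex set of a Cayley complex of the presentation $\langle a,b,w\mid w=[a,b]\rangle$. This complex is the universal covering of a one-holed torus, tiled by pentagons, and its boundary consists of the $w$--edges. Each pentagon has exactly one $w$--edge, so the pentagons are parametrized by $Z$. Adjacency across the $a$-- and $b$--edges defines a measure-preserving graph on them whose components are $4$--regular trees. Choose a one-ended spanning subforest and orient it toward the ends. For each pentagon, delete the edge that is crossed by its outgoing forest edge. The set $\mathcal E$ of the remaining $a$-- and $b$--edges has measure $2-1=1$.

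Together with the $w$--edges, $\mathcal E$ forms a tree on each orbit. Indeed, only finitely many pentagons lie behind a deleted edge, and the rest of the boundary of their union joins its endpoints without using deleted edges. So the graph is connected. A simple cycle would enclose finitely many pentagons, and the forest ray starting in one of them would have to cross it. So there are no cycles.

Since $w$ is ergodic, any two subsets of $Z$ of equal measure are related by a measure-preserving bijection that moves points along $w$--orbits. We apply this to the $a$--edges and to the $b$--edges in $\mathcal E$ separately. This gives measure-preserving bijections $\alpha,\beta\colon\mathcal E\to Z$ that send each edge into the $w$--orbit of its initial, respectively its terminal point. Put $t=\beta\alpha^{-1}$. After collapsing the $w$--lines, the $t$--edges form the same tree as the edges in $\mathcal E$. Hence the $w$-- and $t$--edges form a tree on each orbit, as claimed.
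\end{proof}

Fix a closed oriented surface $\Sigma$ of genus $g\geq2$. For a homomorphism $\rho\colon\Pi\to\Out(\pi_1\Sigma)$ let
\[\Pi^\rho=\{(q,\phi)\in\Pi\times\Aut(\pi_1\Sigma)\mid\rho(q)=[\phi]\}.\]
As $\pi_1\Sigma$ has trivial center, a $\Sigma$--bundle over an aspherical base $B$ with monodromy $\rho$ has fundamental group $(\pi_1B)^\rho$. If $E$ is an oriented $\Sigma$--bundle over a closed oriented surface, we write $E^+$ for its fiber sum with the trivial bundle over the torus.

\begin{lemma}\label{lem:bundles}
Let $E_1,E_2$ be oriented $\Sigma$--bundles over closed oriented surfaces of genus $h_1,h_2\geq1$ whose monodromy homomorphisms have the same image. Then $\pi_1(E_1^+)$ and $\pi_1(E_2^+)$ are measure equivalent.
\end{lemma}
\begin{proof}
\textbf{1)}
Consider one of the bundles, with base of genus $h$. The base of $E^+$ has fundamental group $\Pi=\Pi_0*_{\langle w\rangle}\langle a,b\rangle$, where $\Pi_0$ is free on $x_1,\dots,x_{2h}$ and $w=[a,b]$. The monodromy $\rho$ is trivial on $\langle a,b\rangle$. Let $\Pi$ act on $Z$ by a Bernoulli shift. Then $w$ is ergodic, and Lemma~\ref{lem:handle} gives a transformation $t$. We obtain an action of the free group
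\[\Pi'=\Pi_0*\langle t\rangle=\Pi_0*_{\langle w\rangle}\langle w,t\rangle\]
with the same orbits as $\Pi$. An element of $\langle w,t\rangle\setminus\langle w\rangle$ moves each point by an element of $\langle a,b\rangle\setminus\langle w\rangle$. By the normal form theorem for amalgams, the action of $\Pi'$ is therefore free.

Extend $\rho|_{\Pi_0}$ to $\rho'$ on $\Pi'$ by $\rho'(t)=1$. Since $t$ moves points by elements of $\ker\rho$, the equation $q'z=qz$ with $q'\in\Pi'$ and $q\in\Pi$ implies $\rho'(q')=\rho(q)$. Let $Z'$ be a Bernoulli shift of $\Aut(\pi_1\Sigma)$. Then $\Pi^\rho$ and $(\Pi')^{\rho'}$ act freely on $Z\times Z'$ with the same orbits. So $\pi_1(E^+)$ is measure equivalent to $(\Pi')^{\rho'}$.

\textbf{2)}
It remains to show that the groups $(\Pi')^{\rho'}$ obtained from $E_1$ and $E_2$ are commensurable. For $j\geq1$, the elements $t^ix_lt^{-i}$ with $0\leq i<j$, together with $t^j$, freely generate a subgroup of index $j$ and rank $2hj+1$ in $\Pi'$. After Nielsen moves, $\rho'$ sends its basis to the tuple $(\rho(x_1),\dots,\rho(x_{2h}),1,\dots,1)$.

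Take $j=2h_2$ for $E_1$ and $j=2h_1$ for $E_2$. Both subgroups then have rank $4h_1h_2+1\geq2h_1+2h_2$. The two tuples have the form $(\bar y_1,1,\dots,1)$ and $(\bar y_2,1,\dots,1)$, where $\bar y_1$ and $\bar y_2$ generate the same group. Hence both are Nielsen equivalent to $(\bar y_1,\bar y_2,1,\dots,1)$. The two subgroups are thus isomorphic compatibly with the maps to $\Out(\pi_1\Sigma)$, and their preimages in the groups $(\Pi')^{\rho'}$ are isomorphic subgroups of finite index.
\end{proof}

\begin{theorem}\label{thm:failure}
For every $k\geq1$ there are $c>0$ and a single measure equivalence class of groups such that every rational number in $[-c,c]$ equals $\sign(M)/\chi(M)$ for a closed oriented aspherical $4k$--manifold $M$ with $\pi_1(M)$ in that class. For $k=1$ these manifolds can be taken to be surface bundles over surfaces.
\end{theorem}
\begin{proof}
Let $g\geq3$. By Meyer \cite{meyer} there is a $\Sigma$--bundle $E$ with $\sign(E)>0$ over a closed surface of some genus $h\geq1$. Let $\overline E$ be the same bundle with the orientation of the base reversed. For integers $p,q\geq0$, not both zero, let $E_{p,q}$ be the fiber sum of $p$ copies of $E$ and $q$ copies of $\overline E$, glued by the identity of $\Sigma$. All these bundles have the same monodromy group. By Lemma~\ref{lem:bundles}, the aspherical manifolds $E_{p,q}^+$ have measure equivalent fundamental groups.

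The base of $E_{p,q}^+$ has genus $(p+q)h+1$, and the signature is additive under fiber sums. Therefore
\[\frac{\sign(E_{p,q}^+)}{\chi(E_{p,q}^+)}=\frac{p-q}{p+q}\cdot c,\qquad\text{where }c=\frac{\sign(E)}{4(g-1)h}.\]
The first factor takes every rational value in $[-1,1]$, which settles $k=1$.

For $k>1$ multiply all $E_{p,q}^+$ by $V^{k-1}$, where $V$ is a compact quotient of the complex $2$--ball. This preserves asphericity and measure equivalence, and it multiplies the ratio by $3^{1-k}$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:proportional} and \eqref{eqn:gaboriau}, the groups $\pi_1(E_{p,q}^+)$ fall into infinitely many classes under measure equivalence with a bounded cocycle. Our results leave two questions open. We do not know whether the exponent $n$ in the non-positively curved case can be lowered. In dimensions $4k\geq8$ we do not know whether the remaining Pontryagin numbers are proportional under sufficiently integrable couplings.
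\end{remark}

\end{document}
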